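\documentclass[11pt]{article}
\usepackage[body={16cm,230mm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\TT{\mathbb T}\def\PP{\mathbb P}
\def\cL{\mathcal L}\def\cD{\mathcal D}\def\cT{\mathcal T}
\def\cN{\mathcal N}\def\cY{\mathcal Y}\def\cG{\mathcal G}\def\cB{\mathcal B}
\def\dlog{\mathrm d\log}\def\dd{\mathrm d}

\title{Singularities and differential Galois groups of the\\
$n$-particle terms of the 2D Ising susceptibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The linear differential equations for the $n$-particle terms $\chi^{(n)}$ of
the susceptibility of the square lattice Ising model have been found, from
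very long series, only for $n\le6$. We prove results on these equations for
all odd $n\ge5$, that is, throughout the high temperature expansion.
Every Landau point is a true branch point, and there are no other
singularities off the circle $|s|=1$, apart from $s=0,\infty$.
Each equation has an irreducible factor, of order between $(n-1)^2/2$ and
$\frac12\binom{n+3}5$, whose differential Galois group is the full
symplectic group.

It follows that none of these terms can be built from elliptic integrals,
modular forms and Painlev\'e transcendents, or from solutions of any algebraic
differential equations of order less than $(n-1)^2/2-1$.
\end{abstract}

\section{Introduction}

The free energy and the spontaneous magnetization of the 2D Ising model are
known in closed form, but the zero field susceptibility is not. Most of our
analytic information about it comes from the expansion of Wu, McCoy, Tracy and
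Barouch \cite{WMTB}. For the symmetric model at $T>T_c$, with
$s=\sinh(2J/k_BT)$, this reads
\begin{equation}\label{exp}
k_BT\chi=s^{-1}(1-s^4)^{1/4}\sum_{n\ \rm odd}\chi^{(n)},\qquad
\chi^{(n)}=\sum_{M,N\in\Z}\hat C^{(n)}(M,N),
\end{equation}
where the $\hat C^{(n)}(M,N)$ are the form factors of the pair correlations.
Mangazeev and Guttmann \cite{MG} used Painlev\'e VI theory to express
generating functions of the diagonal form factors through theta functions, and
conjectured a similar formula for nearest neighbours. The goal which they set
beyond this was to perform the sum over the lattice. Here we ask what kind of
function that sum is.

Each $\chi^{(n)}$ satisfies a Fuchsian equation \cite{ONGP}. The equations for
$n=3,4,5,6$ were reconstructed from series and have orders $7,10,33,52$
\cite{Z34,Exp,chi6}. Their small factors are related to elliptic integrals,
modular forms and hypergeometric functions. For $n=5$ there is also an
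irreducible factor of order $12$ \cite{Bos,N10}. Boukraa, Hassani and Maillard
\cite{BHM14} found by computation that its differential Galois group is
contained in $Sp(12,\C)$, and that a factor of order $21$ for $n=6$ has its
group in $SO(21,\C)$. No equation is known for $n\ge7$.

The singularities have been studied for general $n$. Nickel \cite{Nickel}
located a family on $|s|=1$, and Tracy and Widom \cite{TW} proved for even $n$
that the physical branch is smooth at the other points of that circle.
Further candidates, on other branches, come from the Landau conditions
\cite{BHMZ}. In \cite{Exp} the list was shown to be exhaustive for simplified
integrals, from which the fermionic factor is removed. The full fermionic
factor was left untreated there. Moreover, the Landau conditions are only
necessary, so they do not show that a candidate is singular.

To state our result we use the variable $c=2(s+s^{-1})$, the reciprocal of the
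usual $w$. For a point $p=(x,z)$ of the group $\TT=(\C^*)^2$ put
\begin{equation}
f(p)=x+x^{-1}+z+z^{-1},\qquad v(p)=(v_1,v_2)=(x-x^{-1},\,z-z^{-1}),
\end{equation}
and let $E_c=\{f=c\}$. Call $p$ and $q$ {\it parallel} if $v(p)\wedge v(q)=0$.
The set $\cL_n$ of {\it Landau points} consists of the $c\ne0,\pm4$ for which
there are parallel $p,q\in E_c$ and integers $a,b$ with
\begin{equation}\label{landau}
p^aq^b=1,\qquad a+b\ \mbox{odd},\qquad |a|+|b|\le n.
\end{equation}
Nickel's points are those with $b=0$. We also need the set
\begin{equation}
\cD_n=\{4\cos(\pi k/2b):\ 1\le b<n,\ k\in\Z\},
\end{equation}
which lies on $|s|=1$ and contains $0,\pm4$. Let $L_n$ be the differential
operator of least order over $\C(c)$ which annihilates $\chi^{(n)}$.
An operator is {\it branched} at a point if its local monodromy there is not
the identity.

\begin{theorem}\label{main}
Let $n\ge5$ be odd.
\begin{itemize}
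\item[\rm(i)] All solutions of $L_n$ are holomorphic outside
$\cL_n\cup\cD_n\cup\{\infty\}$, and $L_n$ is branched at every point of $\cL_n$.
\item[\rm(ii)] Exactly one irreducible factor $\Lambda_n$ of $L_n$ is branched
at $c_0=4\cos(2\pi/n)$. This factor is branched at every point of $\cL_n$.
Its differential Galois group is $Sp(r_n,\C)$, where $r_n$ is its order.
\item[\rm(iii)] $\frac12(n-1)^2\le r_n\le\frac12\binom{n+3}5$.
\end{itemize}
\end{theorem}

For $n=5$ we get $r_5\ge8$, so in the factorization of \cite{Bos,N10}
$\Lambda_5$ must be the factor of order $12$. The inclusion found in
\cite{BHM14} is then an equality. The additional singularity $w=1/2$ reported
in \cite{Exp} belongs to $\cD_5$.

\begin{corollary}\label{cor}
Let $n\ge5$ be odd. Let $\C(c)=k_0\subset k_1\subset\dots\subset k_\ell$ be
differential fields of meromorphic functions on a disc, each of transcendence
degree at most $r_n-2$ over the preceding one. Then no branch of $\chi^{(n)}$
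lies in $k_\ell$.
\end{corollary}

Since $r_n-2\ge6$, this excludes every finite expression, with arbitrary
compositions and quadratures, in elliptic integrals, modular forms,
Painlev\'e transcendents and their tau-functions.

In section 2 we write $\chi^{(n)}$ as a period, and in section 3 we confine its
singularities. Section 4 recalls some Hodge theory and introduces a local
system $V$ which is branched at all Landau points. The main step is section 5,
where a Liouville argument shows that $V$ stays irreducible on every finite
cover. In section 6 we find $V$ inside $L_n$ and compute its Galois group.
Section 7 bounds its rank, and section 8 lists what remains open.
Two calculations are deferred to the appendices.

Throughout, $n\ge5$ is odd, $d=n-2$ and $m=(n-1)/2$.

\section{Form factors and the spectral curve}

Let $c\ne0,\pm4$. Then $E_c$ is an elliptic curve with four punctures, and its
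holomorphic differential is $\dd u=\dlog z/v_1=-\dlog x/v_2$. Put
\begin{equation}
\sigma=\frac{xz-1}{xz+1},\qquad\tau=\frac{x-z}{x+z},\qquad\kappa=\sigma/\tau .
\end{equation}
A direct calculation gives
\begin{gather}
v_1+v_2=c\sigma,\qquad v_1-v_2=c\tau,\qquad
(1-\sigma^2)(1-\tau^2)=16/c^2,\label{st}\\
(\dd\kappa/\dd u)^2=Q(\kappa):=\tfrac14c^2(1-\kappa^2)^2+16\kappa^2.\label{Q}
\end{gather}
Two points are parallel exactly when they have the same $\kappa$. The zeros of
$\kappa$ are simple. They are the two punctures at which $x/z=-1$ and the two
points $(s,s^{-1})^{\pm1}$. The symmetry $z\to1/z$ takes them to the poles.
So $\kappa$ has degree four, and each of its fibres has the form
$\{p^{\pm1},q^{\pm1}\}$.

\begin{lemma}\label{nonconst}
If $a+b$ is odd, then $p^aq^b$ is not constant along any curve of parallel
pairs $(p,q)$ in $E_c^2$.
\end{lemma}
\begin{proof}
This is clear if $q=p^{\pm1}$ along the curve. Otherwise assume $a\ne0$ and
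follow the curve until $p$ reaches a puncture. Since $\kappa$ is unramified
there, $q$ stays finite, and $p^aq^b$ leaves every compact subset of $\TT$.
\end{proof}

Define $D$ by $x+x^{-1}=c/2+D$, $z+z^{-1}=c/2-D$. If $v(p)$ is proportional to
$(\xi_1,\xi_2)\neq0$, then $D_p$ is a root of
\begin{equation}\label{R}
R(D)=\xi_2^2v_1^2-\xi_1^2v_2^2
=(\xi_2^2-\xi_1^2)(D^2+c^2/4-4)+c(\xi_1^2+\xi_2^2)D .
\end{equation}
Parallel points with the same $D$ are equal or inverse. Hence, for any $c\ne0$,
\begin{equation}\label{DD}
D_pD_q=c^2/4-4\qquad\mbox{if $p,q$ are parallel smooth points of $E_c$ and
$q\ne p^{\pm1}$.}
\end{equation}

On $E_c^n$ put $X=\prod x_i$, $Z=\prod z_i$,
$\dd^nu=\dd u_1\wedge\dots\wedge\dd u_n$ and $G=\prod_{i<j}h_{ij}^2$, where
\begin{equation}\label{h}
h_{ij}^2=-\frac{x_ix_j(z_i-z_j)^2}{z_iz_j(1-x_ix_j)^2}
=-\frac{z_iz_j(x_i-x_j)^2}{x_ix_j(1-z_iz_j)^2}.
\end{equation}
The second expression follows from $f(p_i)=f(p_j)$. So $G$ is regular outside
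$P=\bigcup_{i<j}\{p_ip_j=1\}$. It is invariant under $S_n$ and under the group
$D_4$ generated by $x\to1/x$ and $x\leftrightarrow z$.
Up to a constant depending only on $n$, the form factor $\hat C^{(n)}(M,N)$
\cite{ONGP,MG} equals $I(|M|,N)$, where
\begin{equation}
I(M,N)=\int_{\gamma^n}X^MZ^N\,G\,\dd^nu,\qquad
\gamma=\{|z|=1,\ |x|<1\}\subset E_c .
\end{equation}
Summation gives the usual formula
\begin{equation}\label{repA}
\chi^{(n)}={\rm const}\int_{\gamma^n\cap\{Z=1\}}
\frac{1+X}{1-X}\,\frac{G\,\dd^nu}{\dlog Z}.
\end{equation}

We can also sum along other lines. Take $|c|$ large. Clearly $I(M,N)=I(M,-N)$.
If $N\ge|M|$, the integrands of $I(\pm M,N)$ are regular on
$\{|x|\le1,|z|\le1\}$ at the puncture $(0,0)$. So we may move $\gamma$ across
this puncture to $\{|x|=1,|z|<1\}$, without meeting $P$. The symmetry $x\to1/x$
then gives $I(M,N)=I(-M,N)$. Thus $I(|M|,N)=I(M,N)$ on the half plane
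$lM\ge N$, for every integer $l\ge2$. Summing first over each line
$lM-N={\rm const}$ we obtain
\begin{equation}\label{repB}
\chi^{(n)}={\rm const}\int_{\gamma_l^n\cap\{XZ^l=1\}}
\frac{Z+1}{Z-1}\,\frac{G\,\dd^nu}{\dlog(XZ^l)},\qquad
\gamma_l=\{|xz^l|=1,\ |x|<1\}.
\end{equation}

In both formulae the poles lie on $P$ and on
\begin{equation}
Y_c=\{(p_1,\dots,p_n)\in E_c^n:\ p_1\cdots p_n=1\}.
\end{equation}
The residue on $Y_c$ is $\pm2G\zeta$, where the $d$-form $\zeta$ is defined by
\begin{equation}
\dlog X\wedge\dlog Z\wedge\zeta=\dd^nu .
\end{equation}
A point of $Y_c$ is singular exactly when all the $p_i$ are parallel. So $Y_c$
is singular exactly when $c\in\cL_n$. Appendix B shows that this does not happen
for large $|c|$, and hence the constructible set $\cL_n$ is finite.

We call a form or a cohomology class {\it alternating} if it is
$D_4$-invariant and transforms by the sign character of $S_n$. Since $n$ is odd,
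$\zeta$ and $G\zeta$ are alternating.

Periods of algebraic forms have regular singularities. So the solution space of
$L_n$ is spanned by the branches of $\chi^{(n)}$, the irreducible factors of
$L_n$ correspond to the composition factors of this monodromy representation,
and their Galois groups are the Zariski closures of the monodromy groups
\cite{vdPS}.

\section{Location of the singularities}

Let $\psi$ be one of the characters $z$ or $xz^l$ $(l\ge2)$ of $\TT$, and let
$W_c\subset E_c^n$ be the hypersurface $\psi(p_1\cdots p_n)=1$.

\begin{lemma}\label{triv}
Let $c_*\notin\cL_n\cup\cD_n$.
\begin{itemize}
\item[\rm(a)] The map $(c,X,Z)$ on $\bigcup_cE_c^n$ is topologically trivial
near $(c_*,1,1)$, compatibly with all the loci $p_i=p_j^{\pm1}$.
\item[\rm(b)] Suppose also that $\psi(p^aq^b)\ne1$ whenever $p,q$ are critical
points of $\psi$ on $E_{c_*}$, $a+b$ is odd and $|a|+|b|\le n$. Then the family
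$(W_c,Y_c,P\cap W_c)$ is topologically trivial near $c_*$.
\end{itemize}
\end{lemma}

\begin{proof}
The flat metric on $\TT^n$ is complete. So it suffices to lift the coordinate
vector fields of the base to bounded smooth fields tangent to the given loci.
By a partition of unity this can be done locally, provided the bound is uniform.

In the coordinates $\log x,\log z$ consider the fields ${\bf n}=\bar v/|v|^2$
and ${\bf t}=(-v_2,v_1)/|v|$. Both are bounded near $E_{c_*}$ and invariant
under $p\to p^{-1}$, and $\dd f({\bf n})=1$, $\dd f({\bf t})=0$.
Given a configuration, split the points into classes by the relation
$p_i=p_j^{\pm1}$. A class with representative $p$ has a {\it charge}, the number
of occurrences of $p$ minus that of $p^{-1}$. The sum of the charges is odd.
If the $b_i$ are constant on classes, the field
$\sum_i(\dot c\,{\bf n}+b_i{\bf t})(p_i)$ is tangent, near the configuration, to
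all the loci $p_i=p_j^{\pm1}$. We can prescribe its effect on $\log X,\log Z$
with bounded $b_i$ as soon as two classes of nonzero charge have values of
$\kappa$ a definite distance apart in $\PP^1$.

If this fails along a sequence with $(c,X,Z)\to(c_*,1,1)$, we may assume that
all charged classes converge, in the compactified curve, to one fibre of
$\kappa$. If the limits are all finite, then $c_*\in\cL_n$. Otherwise we may
assume that the fibre is $\kappa=0$. Then $X/Z\to1$ gives $(-1)^as^{2b}=1$,
with $a+b$ odd and $|b|<n$. This forces $b\ne0$ and $c_*\in\cD_n$.
So (a) holds.

For (b), use these fields where $(X,Z)$ is near $(1,1)$. Elsewhere only $\psi$
has to be preserved, and for this we need one charged class away from the
critical points of $\psi$. These points form a fibre of $\kappa$ without
punctures, so the hypothesis provides such a class.
\end{proof}

Fix $c_*\notin\cL_n\cup\cD_n$. We claim that the hypothesis of (b) holds for
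$\psi=xz^l$ with some $l$. The critical points of $xz^l$ are those of slope
$\xi=v_1/v_2=1/l$. Near $\xi=0$ the slope is unramified, so the points of slope
$\xi$ are $p(\xi)^{\pm1},q(\xi)^{\pm1}$ with $p,q$ analytic. Write
$p^aq^b=(e^{\alpha(\xi)},e^{\beta(\xi)})$. Then $\xi\alpha'+\beta'=0$, and so
$\Theta(l)=\alpha(1/l)+l\beta(1/l)$ satisfies $\Theta'(l)=\beta(1/l)$.

Suppose the hypothesis fails for all large $l$. There are finitely many pairs
$(a,b)$. Hence for one of them, and some fixed $h\ge1$, both $\Theta(l)$ and
$\Theta(l+h)$ lie in $2\pi i\Z$ for infinitely many $l$. The difference
$\Theta(l+h)-\Theta(l)$ is analytic at $l=\infty$, so it is constant. Then
$\beta(1/l)$ is periodic, hence constant, and $\alpha$ is constant too. This
contradicts Lemma \ref{nonconst}.

For this $l$, every branch of $\chi^{(n)}$ near $c_*$ is an integral of the form
in \eqref{repB} over a cycle in $W_c\setminus(Y_c\cup P)$. By Lemma
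\ref{triv}(b) it is holomorphic at $c_*$. This proves the first half of
Theorem \ref{main}(i).

\section{Some facts from Hodge theory and the local system $V$}

Let $\tilde\cY\to\PP^1$ be a morphism from a smooth projective variety, with
smooth fibres $\tilde Y_c$ of dimension $d$ over a Zariski open set $\cB$.
The primitive parts of $H^d(\tilde Y_c)$ form a polarized variation of Hodge
structure. Its last Hodge subspace consists of the holomorphic $d$-forms, and on
these the Hodge norm is the $L^2$ norm $\|\cdot\|$. A rational $d$-form is
holomorphic exactly when it is square integrable. We use three known results.

\begin{itemize}
\item[(H1)] A polarized complex variation of Hodge structure on a smooth
algebraic curve is an orthogonal direct sum of subvariations whose local
systems are irreducible \cite[1.13]{Del87}.
\item[(H2)] A class in $H^d(\tilde Y_c,\C)$ which is invariant under the local
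monodromy at $c_1$ extends to the preimage of a small disc about $c_1$
\cite[6.2.9]{BBD}.
\item[(H3)] Let $\cN$ be the logarithm of the unipotent part of the local
monodromy at a normal crossing fibre. Then $\cN^{d+1}=0$. If $d+1$ components of
the fibre meet at a point, the real $d$-torus which shrinks to that point pairs
to zero with $\ker\cN^d$. Indeed, $\ker\cN^d$ is the part of weight $<2d$ of the
limit mixed Hodge structure, and $H^d$ of the local Milnor fibre has weight
$2d$ \cite[Chapters 11, 12]{PS}.
\end{itemize}

We take for $\tilde\cY$ an $S_n\times D_4$-equivariant smooth projective model
of $\cY=\bigcup_cY_c$ which contains the smooth locus of $\cY$. The following
estimate is proved in Appendix B.

\begin{prop}\label{norm}
The form $\zeta$ is square integrable on $Y_c$ for $c\ne0,\pm4$. For every
$\epsilon>0$,
\[
\|\zeta\|=\begin{cases}
O(|c-c_*|^{-\epsilon}),&c\to c_*\in\C\setminus\{4\},\\
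O(|c-4|^{-7/4}),&c\to4,\\
O(|c|^{-n+\epsilon}),&c\to\infty.\end{cases}
\]
\end{prop}

So $\zeta$ is a holomorphic form on $\tilde Y_c$. Let $H$ be the alternating
part of the primitive cohomology, and let $V\subset H$ be the smallest complex
local subsystem such that $\zeta$ is a section of $V\otimes\mathcal O_\cB$. Its
dual $V^\vee$ is the space of periods of $\zeta$. It does not depend on the
model $\tilde\cY$.

\begin{prop}\label{branch}
The local monodromy of $V$ is nontrivial at every $c_1\in\cL_n$.
\end{prop}

\begin{proof}
Let $y=(p_i)$ be a singular point of $Y_{c_1}$. It is isolated, by Lemma
\ref{nonconst}. Write $v(p_i)=(\xi_1,\xi_2)/t_i$. Choose linear coordinates
$\alpha,\beta$ in $\log x,\log z$ with $\dd\beta=\xi_1\dlog x+\xi_2\dlog z$ and
$\partial_\alpha=(-\xi_2,\xi_1)$. Centred at $p_i$, the curve $E_c$ is
\[
\beta_i=t_i(c-c_1)-\tfrac14t_iR'(D_i)\,\alpha_i^2+\cdots,
\]
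with $R$ as in \eqref{R}. The variety $Y_c$ is given by
$\sum\alpha_i=\sum\beta_i=0$.

First, $R'(D_i)\ne0$. Otherwise $D_i$ is a double root, so that
$D_i^2=c_1^2/4-4$ and all the $p_j$ equal $p_i^{\pm1}$. Then $p_i$ has finite
order, so $D_i$ and $c_1$ are real and $|c_1|<4$, which is a contradiction.

Hence the quadratic form $\sum t_iR'(D_i)\alpha_i^2$ has corank at most one on
$\sum\alpha_i=0$, and it is degenerate only if $\sum1/(t_iR'(D_i))=0$. The total
space $\cY$ is singular at $y$ only if $\sum t_i=0$. The latter is impossible if
the points form a single class. If there are two classes $p,q$, with charges
$a,b$, then $R'(D_q)=-R'(D_p)$, and the two conditions become
$a/t_p-b/t_q=0$ and $at_p+bt_q=0$. Together they give $a^2+b^2=0$, which is
false. So at most one of them holds, and in suitable local coordinates the
family is
\[
u_0^k+u_1^2+\dots+u_d^2=t^e,\qquad k\ge2,\qquad k=2\ \mbox{ or }\ e=1,
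\]
where $t$ is a local parameter at $c_1$.

The form $\zeta$ is a unit times the standard residue form. Its integral over a
standard vanishing sphere $\delta$ is not identically zero, because the leading
coefficient is a nonzero Beta integral. On the other hand, $\cY$ is either
smooth at $y$ or has an $A_{e-1}$ singularity of even dimension $d+1$. In both
cases its link is a rational homology sphere. So $\delta$ is rationally
homologous to zero in a punctured neighbourhood of $y$ in $\cY$. If the
monodromy of $V$ were trivial, (H2) would give $\int_\delta\zeta=0$.
\end{proof}

\section{Irreducibility of $V$}

With $e_k$ the elementary symmetric functions, put
\begin{equation}
g_k=e_k(x)+e_k(x^{-1})+e_k(z)+e_k(z^{-1}).
\end{equation}
On $Y_c$ we have $e_k(x^{-1})=e_{n-k}(x)$, similarly for $z$, and $g_1=nc$.
For any $c\in\C$ let $Y_c^{\rm reg}$ be the set where the $n$ equations
$f(p_i)=c$ are transversal on the torus $\TT_n=\{p_1\cdots p_n=1\}$. There
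$\zeta$ is holomorphic and nonzero, being the residue of the invariant volume
form divided by $\prod(f(p_i)-c)$.

\begin{lemma}\label{forms}
For $c\in\cB$, every alternating holomorphic $d$-form on $\tilde Y_c$ is of the
form
\begin{equation}\label{eta}
\eta=(a_0+a_2g_2+\dots+a_mg_m)\,\zeta .
\end{equation}
For every $c\in\C$ the functions $1,g_2,\dots,g_m$ are linearly independent on
$Y_c^{\rm reg}$.
\end{lemma}

\begin{proof}
We follow Khovanskii's method \cite{Kho}. Let $\Delta_i$ be the Newton polygon
of $f(p_i)$ in the character lattice of $\TT_n$. Let $\PP$ be the projective
toric variety of $\sum\Delta_i$, and $\mathcal O(\Delta_i)$ the corresponding
line bundles. Let $\bar Y_c\subset\PP$ be the zero scheme of the $n$ sections
$f(p_i)-c$.

We first show that $\bar Y_c\setminus Y_c^{\rm reg}$ has dimension less than
$d$. Suppose that $C_1,\dots,C_\ell$ $(\ell\ge3)$ are irreducible curves in
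$\TT$, and that a fibre of the product map $\prod C_i\to\TT$ has dimension at
least $\ell-1$. Then some $\ell-1$ of the curves have a one-dimensional product,
so all the $C_i$ are cosets of one subtorus.

Now the preimage in $\TT_n$ of the part of $\bar Y_c$ in a boundary orbit is a
fibre over $1$ of this kind. Each $C_i$ is a component of $E_c$ or one of the
cosets $x/z=-1$, $xz=-1$. For $c\ne0$ the curve $E_c$ is irreducible and is not
a coset, while $E_0$ is the union of these two cosets. An odd number of points
on one of the two cosets cannot have product $1$. So the fibre has dimension at
most $d$, and its image in the boundary orbit has smaller dimension.

The same argument, with $\ell=n-1$, deals with the locus where some $p_i$ is a
node of $E_c$. Note here that the nodes of $E_0$ lie on both cosets. Finally,
the locus where all $p_i$ are parallel smooth points has dimension at most one
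for $c\ne0$, and is empty for $c=0$.

Thus $\bar Y_c$ is a complete intersection in the Cohen--Macaulay variety $\PP$,
and $Y_c^{\rm reg}$ is dense in it. Its dualizing sheaf $\omega$ has the Koszul
resolution with terms $\omega_\PP(\Delta_I)$ in degree $|I|-n$, where
$\Delta_I=\sum_{i\in I}\Delta_i$. The cohomology of $\omega_\PP(\Delta_I)$ lies
in degree $2n-2-\dim\Delta_I$, and has a basis indexed by the lattice points in
the relative interior of $\Delta_I$ \cite[Theorem 9.2.7 and Serre duality]{CLS}.

For $|I|<n$ the polytope $\Delta_I$ is a product of $|I|$ squares, with one
interior point. It contributes a line in total degree $n-2-|I|$. If $|I|=n-2$,
the transposition of the two indices outside $I$ acts trivially on this line,
because the dual line is pulled back from the toric variety of $\Delta_I$. So
these lines do not contribute to the sign representation. The lines with
$|I|=n-1$ give the relations $f(p_i)=c$. Hence the sign part of
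$H^0(\bar Y_c,\omega)$ consists of the forms $g\zeta$, where $g$ is a symmetric
combination of interior monomials of $\sum\Delta_i$, and the only relation is
$g_1=nc$.

A monomial $\prod x_i^{j_i}z_i^{k_i}$ is interior exactly when all the points
$(j_i,k_i)$ lie in one real translate of the open square $|j|+|k|<1$. Such a
translate contains at most two lattice points, and these are adjacent. So $g$
is a combination of $1$, $e_k(x)$ and $e_k(z)$ with $0<k<n$. Holomorphic forms on
a resolution are sections of $\omega$, and taking $D_4$-invariants gives
\eqref{eta}. A section of $\omega$ which vanishes on $Y_c^{\rm reg}$ is zero,
which gives the independence.
\end{proof}

We next describe some charts of $Y_c$ for large $|c|$. The curve $E_c$ contains
four annuli, numbered $1,\dots,4$, on which $x$, $1/x$, $z$, $1/z$ respectively
is close to $c$. On each annulus the other coordinate, say $y$, ranges over
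$|c|^{-1}\ll|y|\ll|c|$. The large quantity equals $c(1+\cdots)$, and
$c\,\dd u=\pm(1+\cdots)\dlog y$. The dots stand for convergent series in $y/c$
and $1/(cy)$ without constant term.

Call ${\bf i}=(i_1,\dots,i_4)$ {\it admissible} if $0\le i_j\le m$ and
$\sum i_j=n$. Place $i_j$ of the points on the $j$-th annulus. The equations
$X=Z=1$ become
\begin{equation}\label{chart}
c^{\,i_1-i_2}\prod_{{\rm annuli}\ 3,4}y=1+\cdots,\qquad
c^{\,i_3-i_4}\prod_{{\rm annuli}\ 1,2}y=1+\cdots .
\end{equation}
Solve each for one of its variables, leaving $y_1,\dots,y_d$. We have
$|i_1-i_2|<i_3+i_4$ and $|i_3-i_4|<i_1+i_2$. So there is a nonempty open set of
$\theta\in\R^d$ such that $|y_k|\asymp|c|^{\theta_k}$ makes all $2n$ quantities
$y^{\pm1}/c$ decay as powers of $|c|$. In this chart, as $c\to\infty$,
\begin{equation}\label{lim}
c^n\zeta\to\pm\dlog y_1\wedge\dots\wedge\dlog y_d,\qquad
c^{-k}g_k\to\sum_{j=1}^4\binom{i_j}k .
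\end{equation}

\begin{lemma}\label{comb}
Let $\phi$ be a function on $\{0,\dots,m\}$ with $\phi(0)=\phi(1)$ and
$\sum_j\phi(i_j)=0$ for all admissible ${\bf i}$. Then $\phi=0$.
\end{lemma}
\begin{proof}
Comparing $(i+1,0,m,m-i)$ with $(i,1,m,m-i)$ shows that $\phi$ is constant.
\end{proof}

\begin{prop}\label{irr}
The pull-back of $V$ to any finite connected cover of $\cB$ is irreducible.
\end{prop}

\begin{proof}
Decompose $H$ on the cover as in (H1), and let $\Pi$ be the projection to one
summand. Then $\eta=\Pi\zeta$ is an alternating holomorphic form, and
$\|\eta\|\le\|\zeta\|$. Write it as in \eqref{eta}. The $a_k$ are finitely
valued analytic functions of $c$, which we now estimate.

Let $c_*\in\C$. By Lemma \ref{forms} there are $m$ points of
$Y_{c_*}^{\rm reg}$ at which the values of $1,g_2,\dots,g_m$ form an invertible
matrix. These points move holomorphically with $c$. By the mean value
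inequality the values of $\eta/\zeta$ there are $O(\|\eta\|)$. Hence
$a_k=O(\|\zeta\|)$ as $c\to c_*$.

As $c\to\infty$, \eqref{lim} and the mean value inequality give
$\eta/\zeta=O(|c|^n\|\eta\|)$ at a point of each admissible chart. The linear map
\[
(b_0,b_2,\dots,b_m)\mapsto
\Bigl(b_0+\sum_{k\ge2}b_k\sum_j\tbinom{i_j}k\Bigr)_{\bf i}
\]
is injective, by Lemma \ref{comb} applied to
$\phi(i)=b_0/4+\sum b_k\binom ik$. Hence $c^ka_k=O(|c|^n\|\zeta\|)$.

Let $k\ge2$, and consider the $j$-th elementary symmetric function of the
branches of $a_k$. By Proposition \ref{norm} it is a rational function of $c$.
Its only possible pole is at $c=4$, of order at most $7j/4$, and it vanishes at
infinity to order at least $2j$. So it is zero, and $a_k=0$.

Thus $\Pi\zeta=a_0\zeta$, and $\Pi^2=\Pi$ gives $a_0=0$ or $1$. So $\zeta$ lies
in a single irreducible summand, and this summand is $V$.
\end{proof}

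\section{A calculation of the Galois group}

We study the local monodromy $\cT$ at $c_0=4\cos\varphi_0$, where
$\varphi_0=2\pi/n$. Since $n$ is odd, $c_0\notin\cD_n$. The next lemma, proved
in Appendix A, says that no other solution of \eqref{landau} interferes there.

\begin{lemma}\label{nickel}
Let $c=c_0$. Then \eqref{landau} has no solution with $p,q$ parallel,
$q\ne p^{\pm1}$ and $ab\ne0$. If $p\in E_c$ and $p^a=1$ with $a$ odd and
$|a|\le n$, then $|a|=n$ and $p$ is one of the four points
$(e^{\pm i\varphi_0},e^{\pm i\varphi_0})$.
\end{lemma}

So $Y_{c_0}$ has just four singular points $y=(p,\dots,p)$. They form one
$D_4$-orbit and do not lie on $P$. Take $\psi=z$, so that $W_c=\{Z=1\}$. The
critical points of $z$ on $E_{c_0}$ are $(1,z_1^{\pm1})$ and $(-1,z_2^{\pm1})$,
with $|z_1|=1\ne|z_2|$. By Lemma \ref{nickel} they satisfy the hypothesis of
Lemma \ref{triv}(b). The proof of Lemma \ref{triv} therefore trivializes
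$(W_c,Y_c,P\cap W_c)$ near $c_0$ outside small balls about the four points.

Near such a point write $z_i=e^{\pm i\varphi_i}$ and $x_i=e^{\pm i\vartheta_i}$,
where $\cos\vartheta_i+\cos\varphi_i=c/2$. Then $Y_c$ is given by
$\sum\varphi_i=\sum\vartheta_i=2\pi$. At the point itself
$\partial_c\vartheta<0$ and $\partial^2_\varphi\vartheta=-2\cot\varphi_0<0$.
Solve for $c$ and apply the real analytic Morse lemma. This gives coordinates
$u_0,\dots,u_d$ on $W_c$, real for real $\varphi_i$, in which $Y_c$ is
\[
u_0^2+\dots+u_d^2=c_0-c .
\]
Let $b_y$ be $\sqrt{c_0-c}$ times the real unit ball, and let
$\delta_y=\partial b_y$. Put $U_c=Y_c\setminus P$. For $\alpha\in H_d(U_c)$ and
$\Gamma\in H_{d+1}(W_c\setminus(Y_c\cup P))$ the Picard--Lefschetz formulae
\cite{FFLP} read
\begin{equation}\label{PL}
(\cT-1)\alpha=\pm\sum_y\langle\alpha,\delta_y\rangle\,\delta_y,\qquad
(\cT-1)\Gamma=\pm\sum_y\langle\Gamma,b_y\rangle\,{\rm tube}(\delta_y).
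\end{equation}

By symmetry the four integrals $\int_{\delta_y}G\zeta$ agree up to sign. Fix one
sphere $\delta=\delta_y$ and put $\Phi=\int_\delta G\zeta$. This function is not
zero. Indeed, for real $c<c_0$ the sphere is real, $\zeta$ is a volume form on
it, and
\[
h_{ij}^2=-\sin^2\tfrac12(\varphi_i-\varphi_j)\big/
\sin^2\tfrac12(\vartheta_i+\vartheta_j)
\]
is negative almost everywhere. By \eqref{PL}, $\cT-1$ sends every solution of
$L_n$ to a multiple of $\Phi$. So at most one irreducible factor of $L_n$ is
branched at $c_0$.

\begin{lemma}
$\Phi$ is a solution of $L_n$.
\end{lemma}
\begin{proof}
Formula \eqref{repA} holds throughout ${\rm Im}\,c>0$. On its cycle $\Gamma$ we
have ${\rm Im}\,x_i<0$, so $\Gamma$ misses two of the four balls. In each of the
other two it is the real locus, which meets $b_y$ transversally in one point.
The symmetry $z\to1/z$ exchanges these two balls and preserves both the oriented
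cycle and the integrand. So the two contributions to \eqref{PL} are equal, and
$(\cT-1)\chi^{(n)}$ is a nonzero multiple of $\Phi$.
\end{proof}

Let $\mathcal M$ be the span of the monodromy orbit of $\delta$ in the dual of
the alternating part of $H^d(U_c,\C)$. By \eqref{PL},
$(\cT-1)\mathcal M\subset\C\delta$. Integration of $G\zeta$ maps $\mathcal M$
into the solutions of $L_n$, with some kernel $\mathcal K$. Integration of
$\zeta$ maps $\mathcal M$ onto $V^\vee$, since $\int_\delta\zeta\ne0$ and $V$ is
irreducible.

If $\mathcal K$ also mapped onto $V^\vee$, then $\cT$ would act nontrivially on
$\mathcal K$, by Proposition \ref{branch}. This would give $\delta\in\mathcal K$,
that is, $\Phi=0$. So $\mathcal K$ maps to zero, and $V^\vee$ is a quotient of
$\mathcal M/\mathcal K$. Hence $V^\vee$ is a composition factor of the solution
space of $L_n$. This is the factor $\Lambda_n$. By Proposition \ref{branch} it is
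branched at every Landau point, which completes the proof of Theorem
\ref{main}(i).

Next, $V$ is symplectic. The image $H'$ of $H$ in $H^d(U_c)$ is a polarizable
rational variation of odd weight. So it is semisimple and carries an invariant
nondegenerate skew form. Since $V$ is irreducible and $\int_\delta\zeta\ne0$,
we have $H'=V\oplus V'$. By \eqref{PL}, $\cT-1$ has rank at most one on $H'$, so
$\cT$ is trivial on $V'$. If $V$ were isotropic, $V^\vee$ would be a quotient of
$V'$, which is impossible. So the form is nondegenerate on $V$, and $\cT$ acts
on $V$ as a transvection.

We finish with the argument of Kazhdan and Margulis \cite[\S5]{WeilI}. Let
$\cG\subset Sp(V)$ be the Zariski closure of the monodromy group. By Proposition
\ref{irr} its identity component $\cG^0$ acts irreducibly. Identify
$\mathfrak{sp}(V)$ with ${\rm Sym}^2V$, so that $\log\cT=\nu^2$ for a vector
$\nu\ne0$. The orbit $O=\cG^0\nu$ is an irreducible variety which spans $V$, and
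$\mu^2\in{\rm Lie}\,\cG$ for all $\mu\in O$. For generic $\mu,\mu'\in O$ the
bracket of $\mu^2$ and $\mu'^2$ is a nonzero multiple of $\mu\mu'$. By
continuity $\mu\mu'\in{\rm Lie}\,\cG$ for all $\mu,\mu'\in O$. Hence
$\cG=Sp(V)$, and Theorem \ref{main}(ii) is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
Write $r=r_n$. We use two standard facts. A nontrivial representation of $Sp(r)$
has dimension at least $r$, and a proper closed subgroup has codimension at
least $r-1$.

Among the connected closed normal subgroups of the Galois group of $L_n$ which
map onto $Sp(V)$, choose $K$ of least dimension. By minimality $K$ is perfect,
and its quotient by its unipotent radical $K_u$ is $Sp(V)$.

We claim that a closed subgroup $K'\subset K$ of codimension at most $r-2$
equals $K$. It maps onto $K/K_u$. So the image of $K'\cap K_u$ in
$K_u/[K_u,K_u]$ is a subrepresentation of codimension less than $r$. The
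quotient is a trivial representation, and it vanishes because $K$ is perfect.
Hence $K'\supset K_u$ and $K'=K$.

Let $\cG_j$ be the Galois group of $L_n$ over $k_j$. Its dimension is the
transcendence degree over $k_j$ of the differential field generated by all
solutions. So $\cG_j$ has codimension at most $r-2$ in $\cG_{j-1}$. By induction
$K\subset\cG_\ell$. If a branch of $\chi^{(n)}$ lay in $k_\ell$, then $K$ would
fix it. Being normal, $K$ would fix all the branches and hence be trivial.
\end{proof}

\section{Bounds for the order of $\Lambda_n$}

For the lower bound we use the monodromy at $c=\infty$. In the chart
\eqref{chart} let $T_{\bf i}$ be the torus $|y_k|=|c|^{\theta_k}$. Choose a
unimodular cone inside the open cone spanned by the allowed vectors
$(\theta,1)$. It defines coordinates $t_0,\dots,t_d$, monomials in the $y_k$ and
$c$. In these, $1/c$ and the leading terms of all the $y^{\pm1}/c$ are monomials
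with positive exponents. By the implicit function theorem the chart extends
smoothly across $t=0$. So on a suitable model $T_{\bf i}$ is a torus as in (H3).
It follows that the rank of $\cN^d$ on $V$ is at least the dimension of the span
of the functions $\int_{T_{\bf i}}\zeta$.

To compute these, let $F_j(M,N)$ be the integral of $x^Mz^N\dd u/2\pi i$ around
the $j$-th annulus, oriented so that $F_j(0,0)\sim1/c$. The torus $T_{\bf i}$
persists when the value $(1,1)$ of $(X,Z)$ is moved in a neighbourhood of
$|X|=|Z|=1$. Expanding its period in a Laurent series in $X,Z$ gives
\begin{equation}
\pm(2\pi i)^{-d}\int_{T_{\bf i}}\zeta=\sum_{M,N\in\Z}\ \prod_{j=1}^4F_j(M,N)^{i_j}.
\end{equation}
Neighbouring annuli give the same integral when $x^Mz^N$ is regular at the
puncture between them. So all four $F_j$ agree for $|M|=|N|$, and
$F_2=F_3=F_4$ for $M>|N|$. By symmetry the sum equals
$S+S_{i_1}+\dots+S_{i_4}$, where
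\[
S=\sum_{|M|=|N|}F_1^n\sim c^{-n},\qquad S_i=\sum_{M>|N|}F_1^iF_2^{n-i}.
\]
We have $F_1=O(c^{M-|N|-1})$ and $F_2=O(c^{-M-|N|-1})$, with $F_1(1,0)\sim1$ and
$F_2(1,0)\sim c^{-2}$. For $i\le m$ the term $(1,0)$ therefore dominates, and
$S_i\sim c^{2i-2n}$. So $S,S_0,\dots,S_m$ are linearly independent. By Lemma
\ref{comb} the periods span a space of dimension at least $m$. Thus $\cN$ has at
least $m$ Jordan blocks of size $n-1$ on $V$, and $r_n\ge(n-1)^2/2$.

For the upper bound take $c$ generic, and recall that $V$ embeds in the
alternating part of $H^d(Y_c)$. Let $\mathcal P$ be the sign part of the direct
image of $\C[n]$ under the product map $E_c^n\to\TT$. For a rank one local system
$\mathcal A$ on $\TT$, the K\"unneth formula gives
\[
H^0(\TT,\mathcal P\otimes\mathcal A)={\rm Sym}^nH^1(E_c,\mathcal A),\qquad
H^{-1}(\TT,\mathcal P\otimes\mathcal A)
=H^0(E_c,\mathcal A)\otimes{\rm Sym}^{n-1}H^1(E_c,\mathcal A),
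\]
and zero in other degrees. The second group vanishes for all but finitely many
$\mathcal A$.

A constructible complex on a torus is perverse if and only if the set of
$\mathcal A$ for which $H^i\ne0$ is empty for $i>0$ and has codimension at least
$-i$ for $i\le0$ \cite{LMW}. So $\mathcal P$ is perverse. It is locally constant
near $1$ by Lemma \ref{triv}(a). Hence the sign part of $H^*(Y_c)$ lies in degree
$d$, and its dimension can be found from Lefschetz numbers.

A permutation with cycle lengths $\nu_1,\dots,\nu_\ell$ has the fixed locus
$\{\prod p_k^{\nu_k}=1\}\subset E_c^\ell$. By Lemma \ref{triv}(a) we may replace
$1$ by a generic point of $\TT$. The complete intersection is then nondegenerate,
and Khovanskii's formula \cite{Kho} gives its Euler characteristic as
$(-1)^\ell4^{\ell-1}e_2(\nu)$. Here each pair $j<k$ contributes the mixed volume
$4\nu_j\nu_k$, and each remaining curve contributes a factor $-4$. So the
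dimension of the sign part is the coefficient of $t^n$ in
\[
\frac18\Bigl(\frac{4t}{1-t}\Bigr)^2\exp\Bigl(4\sum_{k\ge1}\frac{t^k}k\Bigr)
=\frac{2t^2}{(1-t)^6},
\]
which is $2\binom{n+3}5$.

Finally, a permutation combined with a nontrivial rotation in $D_4$ has no fixed
point. Indeed, it has a cycle of odd length, and no point of $E_c$ satisfies
$p=p^{-1}$. So the invariants of the four rotations make up exactly a quarter of
the sign part. This completes the proof of Theorem \ref{main}(iii).

\section{Conclusions and outlook}

We have shown that the large symplectic factor found by computation in
$\chi^{(5)}$ has a counterpart in every later term of \eqref{exp}, that its Galois
group is the whole symplectic group, and that it carries all the Landau
singularities. By Corollary \ref{cor}, the functions which describe single form
factors in \cite{MG} cannot describe their sums over the lattice for any odd
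$n\ge5$.

Theorem \ref{main}(i) also confirms the expectation in \cite{BHM12} that the
singularities of all the $L_n$ together are dense in the plane. The points
$(1,z_1)$ and $(-1,z_2)$ of $E_c$ are always parallel. At any nonreal $c_*$ there
are real $a,b,k$, with $(a,b)\ne0$, such that $a\log z_1+b\log z_2=2\pi ik$. The
left side is a nonconstant analytic function of $c$. Approximating the ray
through $(a,b,k)$ by integer triples with $a$ odd and $b$ even, we get Landau
points which converge to $c_*$.

Several questions are not settled here. We have not found the exact value of
$r_n$, nor the remaining factors of $L_n$, nor which points of
$\cD_n\setminus\cL_n$ are singular. We have also not treated even $n$, where
\cite{BHM14} suggests orthogonal groups. In that case $Y_c$ is singular for every
$c$, and our estimates at $c=0,-4,\infty$ no longer apply.

\appendix

\section{The point $c_0$}

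We prove Lemma \ref{nickel}. Suppose first that $p^a=1$, with $a$ odd and
$|a|\le n$. Then $p=(e^{i\vartheta},e^{i\varphi})$, where
$\vartheta,\varphi\in[-\pi,\pi]$ are multiples of $2\pi/a$ and
$\cos\vartheta+\cos\varphi=2\cos\varphi_0$. If $\vartheta=0$, then
$c_0=|1+e^{i\varphi}|^2$ is $4$ or an algebraic unit. This is false, since
$c_0<4$ and $c_0/2$ is an algebraic integer. Similarly $\varphi\ne0$. So
$|\vartheta|,|\varphi|\ge2\pi/|a|\ge\varphi_0$, and equality must hold throughout.

Now let $p,q$ be parallel, $q\ne p^{\pm1}$ and $ab\ne0$. After inversions we may
write the relation as $p^a=q^b$ with $a>b>0$. By \eqref{DD},
$D_pD_q=-4\sin^2\varphi_0$. So the real parts of $D_p$ and $D_q$ have opposite
signs or both vanish.

For $A=x+x^{-1}$ we have $4\cosh\log|x|=|A-2|+|A+2|$. Hence ${\rm Re}\,D>0$
implies $\bigl|\log|x|\bigr|\ge\bigl|\log|z|\bigr|$, with equality only if
$|x|=|z|=1$, and ${\rm Re}\,D<0$ implies the reverse. The vectors
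$(\log|x|,\log|z|)$ of $p$ and $q$ are positive multiples of each other. So
opposite signs would put both points on $|x|=|z|=1$. There $|D|\le2-c_0/2$, which
contradicts $|D_pD_q|=4-c_0^2/4$.

Thus $D_p$ and $D_q$ are purely imaginary and nonzero. Inverting or conjugating
both points, we may write $x_p=e^{\rho_1+i\varphi_1}$ and
$x_q=e^{\rho_2+i\varphi_2}$, with both points on the curve
\[
\cosh\rho\,\cos\varphi=\cos\varphi_0,\qquad\rho>0,\quad\varphi_0<\varphi<\pi/2 .
\]
Then $a\rho_1=b\rho_2$, so $\rho_1<\rho_2$, and $a\varphi_1-b\varphi_2\in2\pi\Z$.
The function $t=D/2i=\sinh\rho\sin\varphi$ increases along the curve, and
$t_1t_2=\sin^2\varphi_0$.

The slope of the curve is
$\varphi'=\tanh\rho\cot\varphi=\cot\arg\sinh(\rho+i\varphi)$. Since
\[
\sinh^2(\rho+i\varphi)=-\sin^2\varphi_0-t^2+2it\cos\varphi_0,
\]
the slope is a decreasing function of $t+t^{-1}\sin^2\varphi_0$. So it has the
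same value $\mu$ at $\rho_1$ and $\rho_2$, and it is at most $\mu$ on
$(0,\rho_1]$. Also $\tan\varphi>\sinh\rho$ and $\sin\varphi>\tanh\rho$, which give
$\varphi'<\varphi/\rho$. Hence $\varphi/\rho$ decreases and
$\mu<\varphi_2/\rho_2$. Therefore
\[
\frac{\rho_1}{\rho_2}\,\varphi_2<\varphi_1\le\varphi_0+\mu\rho_1
<\varphi_0+\frac{\rho_1}{\rho_2}\,\varphi_2 .
\]
Multiplying by $a$ we get $0<a\varphi_1-b\varphi_2<a\varphi_0<2\pi$, which is a
contradiction.

\section{The norm of $\zeta$}

We prove Proposition \ref{norm}. Let $\mu$ be the measure $|\dd u|^2$ on $E_c$,
regarded as a measure on $\TT$. By \eqref{Q} its image under $\kappa$ is
$4|\dd\kappa|^2/|Q|$. So its total mass $|\mu|$ is locally bounded for
$c\ne0,\pm4$, grows logarithmically at $0,\pm4$, and is $O(|c|^{-2}\log|c|)$ at
infinity. The Jacobian of the product map $E_c^2\to\TT$ is
\[
J_{ij}=v(p_i)\wedge v(p_j)=\pm\tfrac12c^2(\sigma_i\tau_j-\sigma_j\tau_i).
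\]
By B\'ezout's theorem each fibre of this map has at most eight points with
$J_{ij}\ne0$.

\medskip\noindent{\it Finite points other than $0$ and $-4$.}
The integral of $|\zeta|^2$ over the smooth part of a fibre of $E_c^n\to\TT$ is a
lower semicontinuous function on $\TT$. Almost everywhere it is the density of
the convolution $\mu^{*n}$. The density of $\mu*\mu$ is the sum of $|J|^{-2}$
over the fibre. Fourier inversion and the Hausdorff--Young inequality on $\TT$
give
\[
\|\zeta\|^2\le C|\mu|^{n-5}\int|\hat\mu|^5
\le C|\mu|^{n-5}\|\mu*\mu\|_{5/3}^{5/2}
\le C|\mu|^{n-5}\Bigl(\iint|J|^{-4/3}\dd\mu\,\dd\mu\Bigr)^{3/2}.
\]
Now $|J_{ij}|$ is a constant times $|v(p_i)|\,|v(p_j)|$ times the chordal distance
from $\kappa_i$ to $\kappa_j$. The kernel ${\rm dist}^{-4/3}$ belongs to $L^{4/3}$
of the sphere. So Young's inequality gives
\[
\iint|J|^{-4/3}\dd\mu\,\dd\mu\le C\,(\min_{E_c}|v|)^{-8/3}\,
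\bigl\|(1+|\kappa|^2)^2/Q\bigr\|^2_{L^{8/5}(\PP^1)} .
\]
For $c\ne0,\pm4$ the roots of $Q$ are simple, and the right side is locally
bounded. As $c\to4$ we have $|v|^2\ge C^{-1}|c-4|$, and the roots of $Q$ form two
pairs with separation of order $|c-4|^{1/2}$. The right side is then
$O(|c-4|^{-4/3-3/4})$. Hence $\|\zeta\|=O(|c-4|^{-25/16-\epsilon})$, which is
enough.

\medskip\noindent{\it The points $0$, $-4$ and $\infty$.}
Let $\jmath(c)$ be the infimum over $Y_c$ of $\max_{i,j}|J_{ij}|$. Up to sign,
$\zeta=J_{ij}^{-1}\bigwedge_{k\ne i,j}\dd u_k$. Hence
\[
\|\zeta\|^2\le C|\mu|^{n-2}\jmath(c)^{-2}.
\]
It suffices to show that $\jmath(c)$ is bounded below near $0$ and $-4$, and that
$\jmath(c)/|c|^2$ is bounded below near $\infty$. In each case we take a sequence
of points of $Y_c$ which violates the bound, and pass to subsequences freely.

Let $c\to0$. Put $\alpha=(xz+1)^2/xz$ and $\beta=(x+z)^2/xz$. Then
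$\alpha\beta=c^2$, $(c\sigma)^2=c^2-4\beta$ and $(c\tau)^2=c^2-4\alpha$. If all
$\beta_i\to0$ then $X/Z\to-1$, and if all $\alpha_i\to0$ then $XZ\to-1$. So some
$\beta_i$ and some $\alpha_j$ stay away from zero, and $\alpha_i,\beta_j\to0$.
Then $J_{ij}$ stays away from zero.

Let $c\to-4$ with all $J_{ij}\to0$. A point which tends to a puncture has
$\sigma\to\pm1$, $\tau\to\infty$, or the reverse. Both kinds cannot occur, so
assume the first. For such a point $x/z\to-1$, and $c\tau/\sigma\sim2x$ if
$x\to\infty$, while $c\tau/\sigma\sim2/x$ if $x\to0$. Hence $J_{ij}\to0$ makes
all escaping points asymptotic to $p^{\pm1}$, for a single escaping $p$. The two
signs must occur equally often, so the product of these points tends to $1$.

An odd number of points remain. Their limits on $E_{-4}$ are parallel and have
product $1$. On this curve $D=0$ only at the node $(-1,-1)$. By \eqref{DD} the
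limits are therefore the node and $q^{\pm1}$, for a single smooth point $q$. So
$(-1,-1)^aq^b=1$ with $a+b$ odd. Then $b\ne0$ and $q$ lies on $|x|=|z|=1$. But on
that torus $f=-4$ only at the node.

Let $c\to\infty$ with all $\sigma_i\tau_j-\sigma_j\tau_i\to0$. By \eqref{st} each
point has $\sigma^2\to1$ or $\tau^2\to1$. So the $\kappa_i$ have a common limit
$\kappa$, and by symmetry we may assume $|\kappa|\le1$. We use
$xz=(1+\sigma)/(1-\sigma)$ and $x/z=(1+\tau)/(1-\tau)$.

If $\kappa=1$, every point has $x^2\sim c^{\pm2}$, which contradicts $X=1$ for odd
$n$. If $\kappa=-1$, the same holds for $z$. Otherwise the points are of two
kinds. Those with $\tau\to\pm1$ have $x/z\sim((1-\kappa^2)c^2/4)^{\pm1}$ and
$|xz|\asymp1$. Those with $\sigma\to\pm1$ have $|x/z|\asymp1$. Since $X/Z=1$, the
two signs occur equally often among points of the first kind, and their total
contribution to $X/Z$ tends to $1$. So the number of points of the second kind is
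odd. For $\kappa=0$ these have $x/z\to-1$, which contradicts $X/Z=1$. For
$\kappa\ne0$ they have $|xz|\asymp|c|^{\pm2}$, which contradicts $XZ=1$.

\begin{thebibliography}{99}
\bibitem{WMTB} T.T. Wu, B.M. McCoy, C.A. Tracy and E. Barouch,
Phys. Rev. B {\bf13} (1976) 316.
\bibitem{MG} V.V. Mangazeev and A.J. Guttmann, {\it Form factor expansions in the
2D Ising model and Painlev\'e VI}, arXiv:1002.2480.
\bibitem{ONGP} W.P. Orrick, B. Nickel, A.J. Guttmann and J.H.H. Perk,
J. Stat. Phys. {\bf102} (2001) 795.
\bibitem{Z34} N. Zenine, S. Boukraa, S. Hassani and J.-M. Maillard,
arXiv:math-ph/0407060 and arXiv:cond-mat/0502155.
\bibitem{Exp} S. Boukraa, A.J. Guttmann, S. Hassani, I. Jensen, J.-M. Maillard,
B. Nickel and N. Zenine, {\it Experimental mathematics on the magnetic
susceptibility of the square lattice Ising model}, arXiv:0808.0763.
\bibitem{chi6} S. Boukraa, S. Hassani, I. Jensen, J.-M. Maillard and N. Zenine,
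arXiv:0912.4968.
\bibitem{Bos} A. Bostan, S. Boukraa, A.J. Guttmann, S. Hassani, I. Jensen,
J.-M. Maillard and N. Zenine, arXiv:0904.1601.
\bibitem{N10} B. Nickel, I. Jensen, S. Boukraa, A.J. Guttmann, S. Hassani,
J.-M. Maillard and N. Zenine, arXiv:1002.0161.
\bibitem{BHM14} S. Boukraa, S. Hassani and J.-M. Maillard, {\it The Ising model
and special geometries}, arXiv:1402.6291.
\bibitem{Nickel} B. Nickel, J. Phys. A {\bf32} (1999) 3889 and {\bf33} (2000) 1693.
\bibitem{TW} C.A. Tracy and H. Widom, J. Stat. Phys. {\bf156} (2014) 1125.
\bibitem{BHMZ} S. Boukraa, S. Hassani, J.-M. Maillard and N. Zenine,
{\it Singularities of $n$-fold integrals of the Ising class and the theory of
elliptic curves}, arXiv:0706.3367.
\bibitem{vdPS} M. van der Put and M.F. Singer, {\it Galois Theory of Linear
Differential Equations}, Springer, 2003.
\bibitem{Del87} P. Deligne, {\it Un th\'eor\`eme de finitude pour la monodromie},
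Progr. Math. {\bf67}, Birkh\"auser, 1987, 1--19.
\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, {\it Faisceaux pervers},
Ast\'erisque {\bf100} (1982).
\bibitem{PS} C. Peters and J. Steenbrink, {\it Mixed Hodge Structures},
Springer, 2008.
\bibitem{Kho} A.G. Khovanskii, {\it Newton polyhedra and the genus of complete
intersections}, Funct. Anal. Appl. {\bf12} (1978) 38.
\bibitem{CLS} D. Cox, J. Little and H. Schenck, {\it Toric Varieties}, AMS, 2011.
\bibitem{FFLP} D. Fotiadi, M. Froissart, J. Lascoux and F. Pham, Topology {\bf4}
(1965) 159; F. Pham, {\it Singularities of Integrals}, Springer, 2011.
\bibitem{WeilI} P. Deligne, {\it La conjecture de Weil I}, Publ. Math. IH\'ES
{\bf43} (1974) 273.
\bibitem{LMW} Y. Liu, L. Maxim and B. Wang, {\it Perverse sheaves on semi-abelian
varieties}, Selecta Math. {\bf27} (2021) 30.
\bibitem{BHM12} S. Boukraa, S. Hassani and J.-M. Maillard, {\it Holonomic functions
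of several complex variables and singularities of anisotropic Ising $n$-fold
integrals}, arXiv:1207.1784.
\end{thebibliography}

\end{document}
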